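\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{The Distribution of Torsion in Uniformly Random Hypertrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kahle, Lutz, Newman, and Parsons conjectured that the Sylow $p$-subgroup of the first homology of a uniformly random two-dimensional hypertree is asymptotically Cohen--Lenstra distributed. We prove the conjecture for every odd $p$ and disprove it for $p=2$. The deviation at $2$ is accounted for by an extra structure on the dual group, the subgroup generated by cocycles of small support. As in Hodges's work on sandpile groups with pairings, we lift to a larger group and separate its characters into special ones, which give the main term, and codes, which equidistribute. The uniform measure has no determinantal formula, so we classify the characters using log-concavity for matroids, switchings, and a comparison between the core of the hypertree and a configuration model.
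\end{abstract}
\maketitle

\section{Introduction}
A \emph{hypertree} is a two-dimensional simplicial complex on $[n]$ with complete $1$-skeleton and no rational homology in degrees $1$ and $2$. Its first integral homology group is finite but can be very large. Kahle, Lutz, Newman, and Parsons studied uniformly random hypertrees experimentally and conjectured that every Sylow subgroup of this group has the Cohen--Lenstra distribution in the limit \cite[Conjecture 5]{KLNP}; see also \cite{KN,MesLim}. We settle this conjecture at every prime.

Throughout, $T$ is a uniformly random hypertree on $[n]$ and $H=H_1(T;\Z)$. For a set $P$ of primes, $H_P$ is the product of the Sylow $p$-subgroups of $H$ with $p\in P$.

\begin{theorem}\label{main}
Let $P$ be a finite set of odd primes and $G$ a finite abelian $P$-group. Then
\[\lim_{n\to\infty}\Prob(H_P\simeq G)=\frac{1}{|\Aut(G)|}\prod_{p\in P}\prod_{i\ge1}(1-p^{-i}).\]
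In contrast, $\limsup_{n\to\infty}\Prob(|H|\text{ is odd})<\prod_{i\ge1}(1-2^{-i})$.
\end{theorem}

Both assertions come from a statement about $H$ with an extra structure on its dual $\widehat H=H^1(T;\Q/\Z)$. Call a cochain \emph{small} if it is supported on at most $(\log n)^9$ edges. For a complex $Y$, let $\Sigma(Y)\le H^1(Y;\Q/\Z)$ be generated by the classes of small cocycles. We call its elements \emph{special}. Write $\Sigma=\Sigma(T)$. For $\Sigma_G\le\widehat G$, let $\Aut(G,\Sigma_G)$ consist of the automorphisms whose transposes preserve $\Sigma_G$.

\begin{theorem}\label{enriched}
With probability tending to $1$, the group $\Sigma$ is an elementary abelian $2$-group. Its rank is tight, and $\liminf\Prob(\Sigma\ne0)>0$. If $P$ is any finite set of primes, $G$ is a finite abelian $P$-group, and $\Sigma_G\le\widehat G$ is isomorphic to $(\Z/2\Z)^r$, then
\[\Prob\big((H_P,\Sigma_P)\simeq(G,\Sigma_G)\big)=\Prob(\rank\Sigma_P=r)\,\frac{|\mathrm{GL}_r(\F_2)|}{|\Aut(G,\Sigma_G)|}\prod_{p\in P}\prod_{i\ge1}(1-p^{-i})+o(1).\]
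\end{theorem}

Taking $r=0$ gives Theorem \ref{main}. We do not compute the limiting law of $\rank\Sigma$.

\subsection{Hypertrees and their torsion}
Kalai \cite{Kalai} showed that $\sum|H_1|^2=n^{\binom{n-2}{2}}$, the sum being over hypertrees. Weighting by $|H_1|^2$ gives the \emph{determinantal} measure, for which Kahle and Newman made the analogous conjecture \cite{KN}. M\'esz\'aros disproved their conjecture at $p=2$ using five-vertex M\"obius strips \cite{Mes2}, and he suggested that some additional algebraic structure might govern the $2$-torsion. We use the same strips. He also bounded the mod $p$ homology by counting cocycles with graph limits \cite{MesLim}, and studied cocycles of small support \cite{MesSmall}. The closest result to ours is the recent proof of the determinantal conjecture for odd $p$ \cite{Det}.

Under the determinantal measure, the probability that a cochain is a cocycle is an explicit determinant. No such formula is available for the uniform measure, whose faces need not even be negatively correlated \cite{KN}. Linial and Peled \cite{LP} bounded the number of hypertrees, but we know of no earlier result on the law of $H_p$ in the uniform model.

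\subsection{The Cohen--Lenstra heuristics and random matrices}
The distribution in Theorem \ref{main} was proposed for class groups in \cite{CL}. It governs cokernels of Haar-random $p$-adic matrices \cite{FW} and of integer matrices with independent nondegenerate entries \cite{Wood19}. When a random group carries further structure, one expects to count only the automorphisms preserving it. Wood \cite{Wood} and Hodges \cite{Hodges} confirmed this for sandpile groups, where the structure is a pairing. Theorem \ref{enriched} is another instance of the principle.

\subsection{Our methods}
Our plan resembles that of \cite{Hodges}: put the extra structure on the dual group, lift to a larger group where the defining equations can be treated freely, and find the main term among the special terms of a Fourier expansion. Our larger group is $H_1(T^-)$, where $T^-$ is $T$ with boundedly many triangles deleted. We show that each of its characters of bounded order is either special or equidistributed on triangles. Borrowing a word from \cite{Wood}, we call characters of the second kind \emph{codes}.

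Most of the paper proves this classification. Log-concavity shows that fewer than $18\%$ of the edges lie in exactly one triangle. Since $2e\cdot0.18<1$, a switching makes the growth of small cocycles subcritical. Supports of size $o(n^2)$ are handled by a sparsity estimate in the spirit of \cite{ALLM} and by sprinkling \cite{AKS}. For larger supports we pass to the core, as in \cite{DM}, and compare it with a configuration model. There we adapt the idea of pinning variables and adding test equations from work on sparse random matrices \cite{ACGM,Full}.

\subsection{Outline of the paper}
Section \ref{s:back} collects background, and Section \ref{s:special} describes the special characters. Sections \ref{s:I}--\ref{s:IV} prove the classification, Theorem \ref{classification}. Section \ref{s:end} deduces Theorem \ref{enriched}.

\section{Background}\label{s:back}
\subsection{Notation}
Put $N=\binom{n-1}2$ and $\ell=\log n$. An event holds \emph{whp} if its probability tends to $1$, and \emph{overwhelmingly} if it fails with probability $n^{-\omega(1)}$. A statement valid for every fixed value of a parameter is also used with the parameter tending slowly to its limit. The norm $\|\cdot\|$ is the operator norm, and $J$ is the all-ones matrix.

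\subsection{Complexes}
We identify a complex $Y$ with its set of triangles; all $\binom n2$ edges are present. Hypertrees are the bases of the rank $N$ matroid of rational boundaries of triangles. A cochain \emph{violates} a triangle if its sum around that triangle is nonzero. A nonzero coboundary is supported on at least $n-1$ edges, so a hypertree has no nonzero small rational cocycle.

The \emph{degree} of an edge is the number of triangles containing it, and an edge of degree $1$ is \emph{free}. For an edge set $\Gamma$, let $Y(\Gamma)$ be the set of triangles of $Y$ with an edge in $\Gamma$. Those with exactly one such edge are \emph{lonely} for $\Gamma$. Edges are adjacent if they lie in a common triangle of $Y$, and triangles are adjacent if they share an edge. Connectedness refers to these relations. The \emph{incidence graph} joins each triangle to its three edges.

\subsection{Collapses}
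A \emph{collapse} repeatedly \emph{uses} a free edge $e$ to remove its triangle $\sigma(e)$. If we use only edges disjoint from a vertex set $W$, and continue as long as possible, we reach the largest subcomplex $Y^W$ in which no such edge is free. The \emph{core} is $Y^\emptyset$.

Fix a collapse. A used edge $e'\ne e$ is a \emph{child} of $e$ if $e\subset\sigma(e')$. Let $D(e)$ consist of $e$ and its descendants. If $e$ is used, then $D(e)$ is connected and its only lonely triangle is $\sigma(e)$. Moreover, $D(e)$ supports an integer cochain that is nonzero on $e$ and violates only $\sigma(e)$. If all degrees are at most $\ell$ and $|D(e)|\ge\ell^2$ for a used edge $e$, then by passing to children we find a used $e'$ with
\begin{equation}\label{intermediate}
\ell^2\le|D(e')|\le\ell^4.
\end{equation}

\subsection{Random bases of matroids}
\begin{lemma}\label{matroid}
Let $B$ be a uniformly random basis of a matroid of rank $N$.
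\begin{enumerate}
\item \textup{\cite{AOV}} The polynomial $\E\prod_{\sigma\in B}z_\sigma$ is log-concave on the positive orthant.
\item \textup{\cite{BH}} For any set $A$, the sequence $\Prob(|B\cap A|=j)/\binom Nj$ is log-concave with no internal zeros.
\item \textup{\cite{ALOV}} Obtain $B'$ by deleting a uniform element of $B$ and completing uniformly to a basis. Then $\operatorname{Var}F(B)\le\frac N2\E(F(B)-F(B'))^2$ for all real $F$.
\end{enumerate}
\end{lemma}

Each triangle lies in $T$ with probability $3/n$, so the polynomial in (1) is at most $\exp(\frac3n\sum(z_\sigma-1))$. Setting $z=n/3$ on $S$ and $z=1$ elsewhere, we get, for all sets $S,B$ of triangles,
\begin{equation}\label{crude}
\Prob(S\subset T)\le(9/n)^{|S|},\qquad\Prob(|T\cap B|\ge j)\le\big(25|B|/(nj)\big)^j.
\end{equation}
Thus edge degrees have bounded moments. Union bounds give the following, which we often use without comment.

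\begin{lemma}\label{degrees}
Fix a small $\eps>0$. Overwhelmingly, all edge degrees are at most $\ell$; every vertex lies in at most $30n$ triangles; any $\eps n^2$ edges meet at most $\sqrt\eps n^2$ triangles; and any $\eps n$ edges at a common vertex meet at most $\sqrt\eps n$ triangles.
\end{lemma}

\begin{lemma}\label{leaves}
Whp every vertex lies in at most $0.179n$ free edges of $T$.
\end{lemma}
\begin{proof}
Let $(p_j)_{j\ge1}$ be the law of the degree of an edge. Its mean is $3-6/n$, and $j!p_j$ is log-concave by Lemma \ref{matroid}(2). The law $q_j\propto2.82^j/j!$ on $j\ge1$ has $q_1<0.1788$ and mean below $2.999$. If $p_1>q_1$, then $\{j:p_j>q_j\}$ is an initial interval, because $p_j/q_j$ is log-concave. Then $q$ dominates $p$ stochastically, contradicting their means. So $p_1<0.1788$.

Let $Y$ be the centered number of free edges at $x$, and $t_x$ the number of triangles at $x$. An exchange alters $Y$ by at most $4$, and only if one of its two triangles contains $x$. Lemma \ref{matroid}(3) and reversibility give $\E Y^2=O(\E t_x)=O(n)$ and $\operatorname{Var}(Y^2)=O(\E[(Y^2+1)t_x])=O(n^2)$. Hence $\E Y^4=O(n^2)$, and a union bound finishes the proof.
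\end{proof}

\subsection{Quasirandom functions}
View a function $d$ on edges, with average $\bar d$, as a symmetric matrix. It is \emph{quasirandom} if its entries are at most $n^{o(1)}$ in size, $\sum d(e)^2=O(n^2)$, and $\|d-\bar dJ\|=o(n)$. A graph is quasirandom if its indicator is.

We use the following \emph{concentration principle}. Suppose a matrix with entries of size $n^{o(1)}$ depends on $O(n^2)$ independent choices, or on a random permutation of $O(n^2)$ objects, and each choice or transposition affects $n^{o(1)}$ entries. Then whp it is within $o(n)$ of its expectation in operator norm. Indeed, Azuma's inequality bounds all $4^n$ rectangle sums of the difference by $n^{3/2+o(1)}$, so the fourth power of the difference has trace at most $n^{7/2+o(1)}$.

A \emph{local function} of a complex assigns to $e$ a value in $[0,\deg(e)^2]$ determined by the ball of a fixed radius about $e$ in the incidence graph.

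\begin{lemma}\label{local}
A local function $d$ of $T$ is whp quasirandom, with $\bar d=\E\bar d+o(1)$.
\end{lemma}
\begin{proof}
Put $M=d-\E d$. Overwhelmingly an exchange alters $n^{o(1)}$ entries, and by symmetry it alters a given row with probability at most $n^{-1+o(1)}$. By Lemma \ref{matroid}(3), both $\sum_vM_{xv}$ and $\sum_vM_{xv}M_{vy}$ have variance at most $n^{1+o(1)}$. The first bound and symmetry give $|\E M_{xv}M_{vy}|\le n^{-1+o(1)}$ for $x\ne y$. Hence $\E\tr M^4\le n^{3+o(1)}$. The sum $\sum d(e)^2$ is concentrated for the same reason.
\end{proof}

\subsection{Explorations}
To count connected objects we start from an edge and process edges in order of discovery. At each step we list the triangles on the current edge that were not listed before. A listed triangle is a \emph{repeat} if its third vertex, or \emph{apex}, has already been seen. If the candidate triangles at a step have total weight at most $a$, the possible lists have total product weight at most $e^a$. Dividing each step by $e^a$ gives a subprobability measure. So the explorations from a given edge for which these bounds $a$ sum to at most $A$ have total weight at most $e^A$.

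\section{Special characters of a hypertree}\label{s:special}
Let $\mathcal L$ be the event that all edge degrees are at most $\ell$ and the conclusion of Lemma \ref{leaves} holds. For a connected edge set $\Gamma$, put $q(\Gamma)=|T(\Gamma)|+2-v$, where $T(\Gamma)$ has $v$ vertices. This is the number of repeats in an exploration of $\Gamma$.

\begin{lemma}\label{count}
There are constants $C$ and $\rho<1$ such that the following holds for $k\le\ell^9$, $u\le\ell^{10}$, and $q_0\ge0$. The expected number, on $\mathcal L$, of connected sets $\Gamma$ with $k$ edges, at most $u$ lonely triangles, and $q(\Gamma)\ge q_0$ is at most
\[n^2\rho^kC^{u+1}\big(C(k+u)/n\big)^{q_0}.\]
\end{lemma}
\begin{proof}
Fix a possible pair $(\Gamma,S)$, where $S$ has $v\le k+u+1$ vertices and $\Gamma$ has $v_\Gamma$ vertices. Suppose $T(\Gamma)=S$. Delete $S$ and put on each edge of $\Gamma$ a triangle with apex outside $S$, in one of $(n-v)^k$ ways. The result is independent. So $r=|S|-k\ge0$, and some $R\subset S$ of size $r$ completes it to a hypertree $T'$. The edges of $\Gamma$ not in triangles of $R$ are free in $T'$. If $T\in\mathcal L$, then $T'$ has at most $0.18n$ free edges at each vertex.

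Do this for every labelled copy of $(\Gamma,S)$. The operation can be undone given $T'$, $R$, and the copy. To count the copies in $T'$, first place the vertices of $R$, using \eqref{crude}. Then place the other vertices of $\Gamma$ one at a time along free edges, and finally those of $S$. By symmetry we obtain
\[\Prob(T(\Gamma)=S,\ \mathcal L)\le(1+o(1))\binom{k+r}{r}9^r\,0.18^{\,v_\Gamma-3r-1}\,n^{-|S|}.\]

Now explore $\Gamma$, recording which other sides of each listed triangle are in $\Gamma$. Let there be $q$ repeats, and $t_i$ other triangles with $i$ such sides. Then $t_0\le u$, $v_\Gamma\ge2+t_1+t_2$, and $0\le k-1-t_1-2t_2\le2q$. Consequently
\begin{equation}\label{types}
r+t_2\le t_0+q-1,\qquad v_\Gamma\ge k-t_2-2q.
\end{equation}
Put $\eps=10^{-3}$. Since $\binom{k+r}r\le0.99^{-k}100^r$, the probability above is at most
\[0.182^k\,C_1^{u+q+1}\,\eps^{t_0+t_2+q}\,n^{-|S|}\]
for a constant $C_1$. Give weight $1/n$ to the triangles counted by $t_1$, weight $\eps/n$ to those counted by $t_0$ or $t_2$, and weight $\eps/(k+u+1)$ to repeats. Multiply by $\frac12$ for each newly discovered edge of $\Gamma$. At each of the $k$ steps the candidates weigh at most $1+6\eps$. Hence
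\[\sum_{(\Gamma,S)}\eps^{t_0+t_2+q}\Big(\frac n{k+u+1}\Big)^qn^{-|S|}\le n^2(2e^{1+6\eps})^k.\]
The lemma follows with $\rho=0.364\,e^{1.006}<0.996$.
\end{proof}

From now on $X$ denotes the core of $T$, and $E$ the graph of edges covered by $X$.

\begin{corollary}\label{core}
There is $c_0>0$ such that whp:
\begin{enumerate}
\item every connected $\Gamma$ with $\ell^2\le|\Gamma|\le\ell^9$ has at least $c_0|\Gamma|$ lonely triangles;
\item in every collapse of $T$, all used edges have $|D(e)|<\ell^2$;
\item a collapse to $X$ uses every edge outside $E$, so $|X|=|E|-n+1$.
\end{enumerate}
If $K\to\infty$, then whp the sets $D(e)$ with $e$ used and $|D(e)|\ge K$ have total size $o(n^2)$. Lemma \ref{local} also holds for local functions of $X$.
\end{corollary}
\begin{proof}
Lemma \ref{count} gives (1), and \eqref{intermediate} then gives (2). For an unused edge $e\notin E$, the set $D(e)$ would support a nonzero small integer cocycle, which proves (3). The tail bound is Lemma \ref{count} with $u=1$. A triangle $\sigma(e)$ with $|D(e)|\le K$ disappears after $K$ rounds of removing all triangles with free edges. By the tail bound, Lemma \ref{degrees}, and the moment bounds on degrees, a local function of $X$ is therefore approximated in mean square by local functions of $T$.
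\end{proof}

\begin{lemma}\label{special}
Whp $2\Sigma=0$, and $\rank\Sigma$ is tight. Fix $m$, and obtain $T^-$ by deleting $m$ uniformly random triangles of $T$. Whp, if they all lie in $X$ then $\Sigma(T^-)=\Sigma$, and otherwise $2\Sigma(T^-)\ne0$.
\end{lemma}
\begin{proof}
It suffices to consider small cocycles $f$ with connected support $\Gamma$, of size $k$. There are no lonely triangles. The graph $\Gamma$ is not a tree, since orienting a tree from one colour class to the other would give a rational cocycle. As $|T(\Gamma)|\ge k$, we get $q(\Gamma)\ge2$. By Lemma \ref{count}, the expected number of such $\Gamma$ on $\mathcal L$ is bounded, and whp all have $q(\Gamma)=2$. Then $\Gamma$ is unicyclic, and $T(\Gamma)$ imposes $k$ rationally independent equations on its $k$ edges.

Suppose some $xyz\in T$ has all its edges in $\Gamma$. Each of the other $k-1$ equations has the form $f(va)=f(vb)$. For each $v$ these equations form a forest on the edges of $\Gamma$ at $v$. Since $\sum_v(\deg_\Gamma v-1)=k$, all but one of the forests are spanning trees. So, say, $f(xy)=f(xz)$, giving the contradiction $f(yz)=0$. Thus all equations have two terms, and $f$ takes only values $\pm a$ on $\Gamma$. If $2a\ne0$, replacing $a$ by $1$ gives a rational cocycle. Hence $f=\frac12$ on $\Gamma$, which proves the first two claims.

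A deleted triangle $\sigma(e)\notin X$ yields a small integer cocycle of $T^-$, so $2\Sigma(T^-)\ne0$. Conversely, consider connected $\Gamma$ of size at most $\ell^9$ that meet $j\ge1$ deleted triangles and have no other lonely triangles. Meeting $j$ deleted triangles has probability at most $n^{-2j+o(1)}$. So Lemma \ref{count} shows that whp all such $\Gamma$ have $j=1$ and $q(\Gamma)=0$. By \eqref{types}, $t_0=1$ and $t_2=0$. The edges of $\Gamma$ then form a tree under adjacency, hanging from the deleted triangle, and that triangle can be collapsed. So if all deleted triangles are in $X$, no small cocycle of $T^-$ meets them.
\end{proof}

\section{Classifying the characters I: Sparse subcomplexes}\label{s:I}
This section uses only \eqref{crude} and the independence of $T$.

\begin{lemma}\label{sparse}
For $\alpha>0$ there is $\delta(\alpha)>0$ such that the following holds overwhelmingly. Every connected $S\subset T$ with $\ell^{3/2}\le|S|\le\delta(\alpha)n^2$ has an ordering and a set $W$ of at most $\alpha|S|$ vertices such that all but $\alpha|S|$ of its triangles are of two kinds:
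\begin{enumerate}
\item disjoint from $W$, with two edges lying in no earlier triangle;
\item with exactly one vertex in $W$, and the opposite edge in no earlier triangle.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $s=|S|$, $\Lambda=e^{40/\alpha}$, and $\eta=1/(27\Lambda)$. Let $W$ consist of the vertices in at least $\eta n$ edges of $S$. Then $|W|\le6s/(\eta n)$, so there are $e^{o(s)}$ choices of $W$ and a starting edge. For small $\delta(\alpha)$ we also have $|W|\le\eta n$ and $9\Lambda|W|^2\le s$.

Explore $S$. Mark a triangle listed at $e$ if $e\subset W$, or its apex is in $W$, or its apex is joined by an earlier edge to an endpoint of $e$ outside $W$. Unmarked triangles are of the two stated kinds. Give weight $9\Lambda/n$ to marked triangles and $9/n$ to the others. Unless $e\subset W$, at most $3\eta n$ candidates are marked, so the candidates weigh at most $10$. The total weight is thus at most $e^{31s+o(s)}$. By \eqref{crude}, some $S$ of size $s$ has more than $\alpha s$ marks with probability at most $e^{-8s}$.
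\end{proof}

\begin{lemma}\label{free}
There is $\delta>0$ such that whp every $S\subset T$ with $|S|\le\delta n^2$ has at least $|S|/8$ free edges. For a fixed triangle $\tau$, the probability that $T\cup\{\tau\}$ has a circuit of size at most $\delta n^2$ is $O(n^{-2})$.
\end{lemma}
\begin{proof}
We may take $S$ connected, of size $s$. If $s\ge\ell^{3/2}$, apply Lemma \ref{sparse} with $\alpha=1/10$, and let $s_i$ triangles have $i$ vertices in $W$. At least $2s_0+s_1-2\alpha s$ edges avoid $W$, and their degrees sum to $3s_0+s_1$. So at least $s_0+s_1-4\alpha s\ge s/2$ are free.

For smaller $s$, explore with weight $9/(s+2)$ on repeats. The expected number of $S$ with $q$ repeats is at most $n^2C^s((s+2)/n)^q$, so whp always $q\le\max(2,s/8)$. There are at least $1+2(s-q)$ edges, of which at least $s+2-4q$ are free. This suffices unless $s\le6$, $q\le2$, and no edge is free. In that case $S$ has at least $s$ vertices, so each lies in exactly three triangles. Then $S$ contains the boundary of a tetrahedron, which is impossible.

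If $S\cup\{\tau\}$ is a circuit, then $S$ has at most three components and three free edges. Overwhelmingly, $s\le\delta n^2$ therefore implies $3\le s\le3\ell^{3/2}$. Explore $S$ from the edges of $\tau$. Counting edges gives $3+2(s-q)\le3(s+1)/2$, so $q\ge\lceil(s+3)/4\rceil\ge2$. Summing $C^s((s+3)/n)^q$ gives $O(n^{-2})$.
\end{proof}

In particular, the density $\mu=|E|/\binom n2$ is whp bounded below. The \emph{link} of a vertex $w$ is the graph of pairs $xy$ such that $wxy$ is in the complex.

\begin{lemma}\label{linksparse}
For $c>0$ there is $\eta>0$ such that whp, in every link of $T$, any $z\le\eta n$ vertices span at most $(1+c)z+2$ edges.
\end{lemma}
\begin{proof}
By \eqref{crude}, the failure probability is at most $n\sum_{z\le\eta n}(en/z)^z(13z/n)^{(1+c)z+2}=O(1/n)$.
\end{proof}

\section{Classifying the characters II: Cochains of small density}\label{s:II}
A sparse cocycle could be concentrated at a few vertices, whose links it would cut. We first exclude such cuts. Let $L_w(Y)$ be the link of $w$ in $Y^{\{w\}}$. The \emph{excess} of a vertex set in a graph is the maximum, over its subsets, of the number of spanned edges minus the number of vertices.

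\begin{lemma}\label{links}
For $\eta>0$ there is $\eta'>0$ such that whp, for every $w$, every cut of $L_w(T)$ whose sides both have excess at least $\eta n$ is crossed by more than $\eta'n$ edges.
\end{lemma}
\begin{proof}
We work on the events established so far and show that a fixed $w$ fails with probability $O(n^{-2})$. Let Lemma \ref{linksparse}, with $c=\eta/4$, apply to sets of size at most $2\eta_1n$. Put $t=\eta/6200$ and $\gamma=\eta_1^2\delta t/70$. Then choose $\eps\ll\gamma^2$ and $\eta'\ll\eps\eta$.

Delete the triangles of $T$ independently, with probability $t$ if they contain $w$ and $t/n$ otherwise. Call the result $Y$. Overwhelmingly at most $62tn$ triangles are deleted.

\emph{Step 1: $L_w(Y)$ misses at most $\eta n/4$ edges of $L_w(T)$.}
Consider connected sets $\Gamma$ of at most $\ell^9$ edges avoiding $w$, such that all but at most one of the lonely triangles contain $w$ or are deleted. Suppose $j$ triangles of $T(\Gamma)$ contain $w$ and there are $d$ other lonely triangles. Then $q(\Gamma)\ge j-1$, and for $d\ge1$ the required deletions have probability at most $dn^{1-d}$. By Lemma \ref{count}, outside an event of probability $O(n^{-2})$, all these sets have $|\Gamma|<\ell^2$ and $j\le8$.

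By \eqref{intermediate}, all used edges in the collapse of $Y$ to $Y^{\{w\}}$ now have $|D(e)|<\ell^2$. Suppose $wxy\in Y\cap T^{\{w\}}$ is removed in this collapse. Then $D(xy)$ meets a deleted triangle, since otherwise the same removals could be made in $T$. No edge lies in nine such sets $D(xy)$, as their union would have $j\ge9$. So at most $25\cdot62tn=\eta n/4$ edges are lost.

\emph{Step 2: a bad cut gives a sparsely occupied set of triangles determined by $Y$.}
Start with the trivial partition of the vertices of $L_w(Y)$. While some cut with at most $\eta'n$ edges divides a part into two pieces of size at least $\eps n$, divide that part. We end with at most $1/\eps$ parts and at most $\eta'n/\eps$ edges between parts.

Let $(U_1,U_2)$ be a cut contradicting the lemma. After Step 1 and the removal of edges between parts, each $U_i$ still has excess at least $\eta n/2$. So it meets some part $Z_i$ in at least $\eta_1n$ vertices. Otherwise we could group its pieces into boundedly many sets of size at most $2\eta_1n$, and its excess would be at most $\eta n/4+O(1)$. By construction $|Z_i\setminus U_i|<\eps n$. Hence $Z_1\ne Z_2$, and $L_w(T)$ has at most $(\eta'+\sqrt{2\eps})n\le\gamma n$ edges between them.

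The rational cochains on $[n]\setminus\{w\}$ that satisfy all triangles of $Y$ avoiding $w$ form a space of dimension $O(n)$. So its members with support smaller than $\ell^2$ cover only $O(n\ell^2)$ edges. These include every $xy$ with $wxy\in T\setminus T^{\{w\}}$, by Corollary \ref{core}(2). Let $B$ consist of the triangles $wxy$ with $x\in Z_1$, $y\in Z_2$, and $xy$ not covered. Then $|B|\ge\eta_1^2n^2/2$ and $|T\cap B|\le\gamma n$. Given $Y$, there are at most $\eps^{-2}$ candidates for $B$.

\emph{Step 3: sprinkling.}
Let $B=B(Y)$ be any set of at least $\eta_1^2n^2/2$ triangles containing $w$. Call $(T,Y)$ good if all but $\eta_1^2n^2/4$ triangles $\tau\ni w$ lie outside $T$ and have a circuit in $T\cup\{\tau\}$ with at least $\delta tn/4$ deleted triangles avoiding $w$. By Lemma \ref{free} and the inequalities of Markov and Chernoff, $(T,Y)$ is bad with probability $O(n^{-2})$.

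Let $p_i=\Prob(|(T\setminus Y)\cap B|=i)$, and let $p_i'$ be the contribution of bad pairs. In a good pair we can exchange a deleted triangle avoiding $w$ for a member of $B$ in at least $\eta_1^2\delta tn^3/16$ ways. This fixes $Y$, raises $i$ by one, and multiplies the probability of the pair by $n$. It can be undone in at most $(i+1)n^3$ ways. So $p_i\le p_i'+p_{i+1}/2$ for $i\le2\gamma n$. Iterating gives $\sum_{i\le\gamma n}p_i=O(n^{-2})$, as required.
\end{proof}

\begin{theorem}\label{gap}
For each $m$ there is $\eps_0>0$ such that whp the following holds. Let $T^-$ be $T$ with at most $m$ triangles of $X$ deleted. Then every $\Q/\Z$-valued cocycle of $T^-$ that is nonzero on at most $\eps_0n^2$ edges of $E$ is special.
\end{theorem}
\begin{proof}
Let $d(e)$ be the degree in $X$, and put $I(\Gamma)=\sum_{e\in\Gamma}(d(e)-2)$ for $\Gamma\subset E$. We choose small constants $\beta,\alpha,\eps_0$ in this order. Take a representative $f$ minimizing $\Psi=\sum(d(e)-2+\beta)$, summed over its support in $E$. Then $\Psi\le3\sqrt{\eps_0}n^2$.

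Let $\Gamma$ be a component, under adjacency in $X$, of this support. Put $\bar\Gamma=\bigcup_{e\in\Gamma}D(e)$. Extend $f|_\Gamma$ by zero to $E$, and then uniquely to a cochain $f_\Gamma$ satisfying $T\setminus X$. It is a cocycle of $T^-$ supported in $\bar\Gamma$, and $f=\sum_\Gamma f_\Gamma$. If $|\Gamma|<\ell^2$, then $f_\Gamma$ is small. Suppose for a contradiction that $|\Gamma|\ge\ell^2$. Let $S=T(\bar\Gamma)$, and let $N_3(\Gamma)$ count the triangles of $X$ with three edges in $\Gamma$.

\emph{The support branches.}
Cutting up a spanning tree partitions $\Gamma$ into connected pieces $Q$ with $\ell^2\le|Q|\le\ell^4$. The lonely triangles of $\bar Q$ are the triangles of $X$ with one edge in $Q$. If $N_i$ triangles of $X$ have $i$ edges in $Q$, then $N_1+2N_2+3N_3=2|Q|+I(Q)$, and connectedness gives $N_2+2N_3\ge|Q|-1$. Hence
\[c_0|\bar Q|\le N_1\le I(Q)+N_3(Q)+2.\]
Summing, and using $|S|\le2|\bar\Gamma|+I(\Gamma)$, gives an absolute $c_1>0$ with
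\begin{equation}\label{branch}
c_1|S|\le I(\Gamma)+N_3(\Gamma)\le4\Psi/\beta.
\end{equation}

\emph{The branching occurs in links.}
For small $\eps_0$, Lemma \ref{sparse} applies to $S$ and provides $W$. Let $S^*=S\cap T^W$. Let $\Gamma^*$ consist of the edges of $\bar\Gamma$ that avoid $W$ and are covered by $S^*$, and let $a(\sigma)$ count the edges of $\sigma$ in $\Gamma^*$. Write $\sum_{S^*}a(\sigma)=2|\Gamma^*|+I^*$. Edges of $\Gamma^*$ have degree at least $2$ in $S^*$, and $X\subset T^W$. So $I^*$ bounds the contribution to $I(\Gamma)$ of the edges avoiding $W$.

Triangles of the two kinds in Lemma \ref{sparse} introduce at least $a(\sigma)-1$ and $a(\sigma)$ edges of $\Gamma^*$, respectively. This lower bound for $|\Gamma^*|$ rearranges to
\[I^*+\sum_{\sigma\in S^*,\ \sigma\cap W=\emptyset}(a(\sigma)-2)+\sum_{\sigma\in S^*,\ \sigma\cap W\ne\emptyset}a(\sigma)\le4\alpha|S|.\]
A negative term equals $-1$ and comes from a violated triangle, so there are at most $m$. Call $\sigma\in S^*$ \emph{awkward} if it has at least two vertices in $W$, or has one and $a(\sigma)=1$. Both the number of awkward triangles and $I^*+N_3(\Gamma)$ are at most $6\alpha|S|$.

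For $w\in W$, let $\Gamma_w$ be the set of edges of $\Gamma$ at $w$. Let $b_w$ be $m+1$ plus the number of awkward triangles at $w$. By \eqref{branch}, $\sum_wI(\Gamma_w)\ge c_1|S|/2$, whereas $\sum_w(|\Gamma_w|+b_w/\alpha)\le(m+25)|S|$. So some $w$ has
\begin{equation}\label{vertex}
I_w:=I(\Gamma_w)\ge c_2(|\Gamma_w|+b_w/\alpha),
\end{equation}
where $c_2>0$ depends only on $m$.

\emph{The link of $w$ has a forbidden cut.}
If an edge $xy$ of $L_w(T)$ has $f_\Gamma(wx)\ne f_\Gamma(wy)$, then $wxy$ is violated or awkward. So at most $b_w$ edges join different level sets of $f_\Gamma(w,\cdot)$. For a union $U$ of level sets, put $U'=\{x\in U:wx\in E\}$ and $I(U)=\sum_{x\in U'}(d(wx)-2)$. Summing degrees in the link of $w$ in $X$ shows that $U'$ spans at least $|U'|+(I(U)-b_w)/2$ edges.

Apply this to the union of the nonzero level sets. By \eqref{vertex} and Lemma \ref{linksparse} with $c=c_2/4$, we get $I_w\ge c_3n$, where $c_3>0$ depends only on $m$. Set $\beta=c_3/12$.

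If every nonzero level set has $I<I_w/3$, we can divide them into two unions with $I\ge I_w/3$. Otherwise let $U$ be one with $I(U)\ge I_w/3$. Subtracting its value from $f(w,\cdot)$ is a change by a coboundary, so it cannot decrease $\Psi$. Thus the zero level set has $I\ge I_w/3-\beta n\ge I_w/4$. Either way we obtain a cut of $L_w(T)$ whose sides have excess at least $c_3n/10$. It is crossed by at most $b_w\le60\alpha n/c_2$ edges. For small $\alpha$ this contradicts Lemma \ref{links}.
\end{proof}

\section{Classifying the characters III: Counting cores}\label{s:III}
We show that, up to a factor $e^{o(n^2)}$, the core is distributed as though acyclicity were not imposed. The first lemma says that only Hall's condition obstructs nearly full rank.

\begin{lemma}\label{rank}
Fix a prime $p$ and $\eta>0$. All complexes $Y$ outside a family with $\sum(9/n)^{|Y|}=e^{-\omega(n^2)}$ have the following property. For every $S\subset Y$ and edge set $\Gamma_0$, the $\F_p$-cocycles of $S$ supported in $\Gamma_0$ form a space of dimension at most
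\[\max_{\Gamma\subset\Gamma_0}\big(|\Gamma|-|S(\Gamma)|\big)+\eta n^2.\]
In particular, $T$ has this property whp.
\end{lemma}
\begin{proof}
Let $\mathcal U$ be this space and $\Gamma$ the union of the supports of its members. Call a triangle null if it has an edge in $\Gamma$ and no member of $\mathcal U$ violates it. Suppose there are more than $n^{5/2}$ null triangles. Then some vertex $v$ is the apex of null triangles over $n^{3/2}$ edges of $\Gamma$. Requiring the cocycles to vanish on all edges at $v$ costs at most $n$ dimensions and removes those $n^{3/2}$ edges from $\Gamma$. After at most $\sqrt n$ such rounds, at most $n^{5/2}$ triangles are null.

Now $\dim\mathcal U=|\Gamma|-|S_0|$, where $S_0\subset S(\Gamma)$ is a basis of the equations on $\Gamma$. The pair $(\Gamma,S_0)$ determines the null triangles, which include $S(\Gamma)\setminus S_0$. If the property fails, this last set has at least $j=\lfloor\eta n^2/2\rfloor$ members. Such $Y$ have total weight at most $e^{O(n^2)}\binom{\lfloor n^{5/2}\rfloor}{j}(9/n)^j=e^{-\omega(n^2)}$.
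\end{proof}

Let $\kappa=6\binom n3/\binom n2^3$ be the probability that an ordered triple of edges forms a triangle. The next lemma uses the entropy method as in \cite{LL} and the random greedy process as in \cite{Spencer}.

\begin{lemma}\label{compare}
Let $d_1,d_2,d_3$ be quasirandom nonnegative integer functions with the same sum $k$. Let $A=k!^3/\prod_{i,e}d_i(e)!$ be the number of sequences of $k$ triples of edges in which $e$ occurs $d_i(e)$ times in position $i$.
\begin{enumerate}
\item At most $e^{o(n^2)}\kappa^kA$ of these sequences consist of triangles.
\item Suppose $\min(d_i,K)$ is quasirandom for each fixed $K$. Then at least $e^{-o(n^2)}\kappa^kA$ sequences of $k$ ordered triangles have multiplicities differing from the $d_i$ by $o(n^2)$ in total.
\end{enumerate}
\end{lemma}
\begin{proof}
If $k=o(n^2)$, then $\kappa^kA$ is within a factor $e^{o(n^2)}$ of the number of all sequences of ordered triangles, and both claims hold. So let $k=\Theta(n^2)$.

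(1) Reveal a uniformly random such sequence term by term. With $j$ terms left, let $q_i$ be the normalized remaining multiplicities, and $z_j$ the mass that $q_1\otimes q_2\otimes q_3$ gives to triangles. The product of the masses of the successive terms is always $1/A$. By Gibbs' inequality the entropy is at most $\log A+\sum_j\log\E z_j$. The remaining terms form a uniform $j$-subset of the sequence, and $\tr(d_1d_2d_3)=(1+o(1))\kappa k^3$. So
\[\E z_j\le(1+o(1))\kappa+n^{o(1)}/(jk)+j^{-2},\]
which is $(1+o(1))\kappa$ for $j\ge n^{7/4}$. For smaller $j$ use $z_j\le1$.

(2) Fix $\eta>0$, and truncate the $d_i$ at a constant $K$ so that each loses at most $\eta k$. For $(1-2\eta)k$ steps, choose an ordered triangle with probability proportional to the product of its three current multiplicities, and reduce these by one. Let $\Delta$ be the largest deviation of a rectangle sum of a current $d_i$ from the value predicted by its average. In one step each such deviation changes by $O(1)$. By the triangle counting lemma, its conditional mean change is $O_{K,\eta}(\Delta/n^2+1/n)$. Azuma's inequality for all rectangles and Gronwall's inequality show that whp $\Delta=o(n^2)$ throughout.

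Each such run has probability at most $\prod_{i,e}d_i(e)!\big/\prod_{2\eta k<j\le k}\big((1-o(1))\kappa(j-\eta k)^3\big)$. Completing the runs by arbitrary triangles gives at least $e^{-O(\eta\log(1/\eta))n^2}\kappa^kA$ sequences. Let $\eta\to0$ slowly.
\end{proof}

\begin{lemma}[Bordenave, Lelarge, and Salez \cite{BLS}]\label{bls}
Let finite bipartite graphs converge locally to the unimodular two-type Galton--Watson tree whose left and right degrees have finite means and generating functions $L$ and $R$. Then the fraction of left vertices missed by a maximum matching tends to
\[\max_{0\le z\le1}\Big[L\Big(1-\frac{R'(z)}{R'(1)}\Big)-\frac{L'(1)}{R'(1)}\big(1-R(z)-(1-z)R'(z)\big)\Big].\]
\end{lemma}

It is enough that the universal covers converge. Indeed, a bipartite multigraph has finite covers of arbitrarily large girth, and the fractional matching ratio is unchanged by covers.

Let $\mathbb T$ be the tree with $R(z)=z^3$ and $L(z)=(e^{\lambda z}-1-\lambda z)/(e^\lambda-1-\lambda)$, where $\lambda=2.149\ldots$ makes $L'(1)=3$. The function to be maximized is $\Phi(z)=L(1-z^2)-(1-3z^2+2z^3)$, and
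\begin{equation}\label{Phi}
\Phi(0)=\Phi(1)=0,\qquad\Phi<0\text{ on }(0,1).
\end{equation}
To see the inequality, note that $\Phi'$ has the sign of $\log(1+(e^\lambda-1)(1-z))-\lambda(1-z^2)$. This function vanishes at $0$ and $1$, is initially negative, and has negative third derivative. So it has at most one zero in $(0,1)$.

Let $E$ now be any quasirandom graph of density bounded below, and put $k=|E|-n+1$. A \emph{core on $E$} is a set of $k$ triangles of $E$ covering each edge at least twice. A \emph{word} is a sequence of $k$ ordered triples of edges of $E$, not necessarily triangles, in which each edge occurs at least twice. Put
\[Z(E)=\frac{\kappa^k}{6^kk!}\,\#\{\text{words}\}.\]

Fix $r$ and $K$, and define \emph{types} of edges recursively. There is one type of depth $0$. At depth $j+1$, the type of $e$ is $*$ if $e$ occurs more than $K$ times. Otherwise it is the multiset, over the occurrences of $e$, of the unordered pairs of depth $j$ types of the other two entries. There are finitely many types of depth $r$, and changing one triple alters boundedly many of them.

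The \emph{plan} of a word records the depth $r$ types. It also records, for each ordered triple $t$ of types, the multiplicity functions $d_{t,1},d_{t,2},d_{t,3}$ of the triples of type $t$. Any interleaving of sequences with these multiplicities is a word with the same plan, by induction on the depth.

In a uniformly random word, the edge multiplicities are independent samples from $L$ conditioned on their sum. The conditioning has probability $n^{-O(1)}$, and given the multiplicities we have a configuration model. By Hoeffding's and Azuma's inequalities,
\begin{equation}\label{words}
\Prob(\text{some type frequency differs from that of }\mathbb T\text{ by more than }\eta)\le e^{-cn^2},
\end{equation}
where $c>0$ depends on $\eta,r,K$. Permuting $E$ at random and using the concentration principle shows that whp the $d_{t,i}$ and their truncations are quasirandom.

\begin{theorem}\label{transfer}
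Fix $c>0$. For each such $E$, let $\mathcal B(E)$ be a family of at most $e^{-cn^2}Z(E)$ cores on $E$. Then whp the core of $T$ lies in none of these families.
\end{theorem}
\begin{proof}
Let $\mathcal T$ be the set of hypertrees. An \emph{attachment} for $E$ is a set of triangles that collapses completely using exactly the edges outside $E$. Let $a(E)$ be the number of attachments. By Corollary \ref{core}, it suffices to prove
\begin{equation}\label{total}
\sum_EZ(E)a(E)\le e^{o(n^2)}|\mathcal T|.
\end{equation}

Let $r,K\to\infty$ slowly, and apply Lemma \ref{compare}(2) to each $t$ in the plan of a typical word. Each resulting sequence of triangles differs in $o(n^2)$ terms from a word with that plan. So it determines the plan, and the class $t$ of each term, up to $e^{o(n^2)}$ choices. We obtain at least $e^{-o(n^2)}6^kk!Z(E)$ sequences. By \eqref{words}, Lemma \ref{bls}, and \eqref{Phi}, all but $o(n^2)$ terms of each can be matched to distinct edges of $E$ that they contain.

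Forget the order within triangles and insert an attachment, in $a(E)N!/k!$ ways. This gives sequences of $N$ triangles with matchings of size $N-o(n^2)$. Each arises $e^{o(n^2)}$ times, even as $E$ varies. To see this, mark the $o(n^2)$ original terms not inside $E$, and the $o(n^2)$ edges of $E$ lying in fewer than two of the other original terms. Collapsing the unmarked terms without using marked edges removes exactly the attachment and recovers $E$.

By \eqref{crude}, $|\mathcal T|\ge(n/9)^N$. So only $e^{-\omega(n^2)}N!|\mathcal T|$ sequences have $\eta n^2$ repeated terms or fail Lemma \ref{rank}. Letting $\eta\to0$ slowly, the remaining sequences we constructed have rational rank at least $N-s$, with $s=o(n^2)$.

A flat of corank $j$ misses at least $jn/3$ triangles, since $T$ has at least $j$ triangles outside it and each triangle is in $T$ with probability $3/n$. So the number $I_j$ of independent sets of size $N-j$ satisfies $I_j\,jn/3\le NI_{j-1}$. The number of sequences of rank at least $N-s$ is therefore at most
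\[\binom Ns(N-s)!\,I_s\binom n3^s\le N!\,|\mathcal T|\,\frac{N^{2s}}{s!^2}=e^{o(n^2)}N!\,|\mathcal T|.\]
This proves \eqref{total}.
\end{proof}

\begin{corollary}\label{limit}
The incidence graph of $X$ converges locally in probability to $\mathbb T$. At most $e^{o(n^2)}Z(E)$ cores on $E$ have a quasirandom degree function.
\end{corollary}
\begin{proof}
By Corollary \ref{core} and the concentration principle, whp most of the $6^kk!$ words listing $X$ have quasirandom $d_{t,i}$. By Lemma \ref{compare}(1), at most a fraction $e^{o(n^2)}\kappa^k$ of the words with such a plan consist of triangles. Now \eqref{words} and Theorem \ref{transfer} show that the type frequencies converge. By \eqref{crude}, the expected number of incidence cycles of any fixed length is $O(n)$. This gives the first claim. The second is the same count with $r=0$.
\end{proof}

\section{Classifying the characters IV: Cochains of positive density}\label{s:IV}
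Call a core \emph{typical} if it has the properties shown so far to hold whp for $X$. In this section, until Theorem \ref{classification}, $X$ may be any typical core on $E$.

A \emph{hinge} is an edge of degree $2$ such that the four other sides of its triangles have degree at least $3$. By Corollary \ref{limit}, there are $(1+o(1))h$ hinges, where $h$ is a positive constant times $|E|$. All but $o(n^2)$ of them lie in at least $\mu^2n/2$ triangles of the graph $E$. Select each of these independently with probability $\eps$, and discard those that share a side with another selected hinge.

Let $F$ be the remaining set, $s=|F|$, $E^-=E\setminus F$, and $X^-=X\setminus X(F)$. Every edge of $E^-$ has degree at least $2$ in $X^-$. A \emph{completion} puts on each edge of $F$ two distinct triangles with their other sides in $E^-$. Every completion is a core on $E$.

\begin{lemma}\label{resample}
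Fix $c>0$ and a sufficiently small $\eps>0$. Let $\mathcal B$ be a family of typical cores. Suppose that for each $X\in\mathcal B$, with probability at least $1/2$ over $F$, at most a fraction $e^{-cs}$ of the completions of $X^-$ lie in $\mathcal B$. Then whp the core of $T$ is not in $\mathcal B$.
\end{lemma}
\begin{proof}
Fix $E$. Whp $(1+o(1))\eps h$ hinges are selected, $O(\eps^2n^2)$ are discarded, and at most $2\eps n$ meet any vertex. By the concentration principle, $F$, $E^-$, and the degree function of $X^-$ are whp quasirandom, since their expectations agree with local functions off $o(n^2)$ edges. The expected degree added by a uniform completion is then bounded, and is a constant plus $o(1)$ on almost all of $E^-$. So at least half of the completions have quasirandom degrees.

Count the pairs $(X,F)$ with $X\in\mathcal B$ for which these statements and the hypothesis hold. Each $X$ gives at least $\binom h{\eps h}e^{-O(\eps^2\log(1/\eps))n^2}$ pairs. Grouping by $X^-$, the number of pairs is at most $2e^{-c\eps h/2}$ times the number of pairs $(X',F)$ with $X'$ a completion with quasirandom degrees. Here $F$ consists of hinges of $X'$, of which there are $h+O(\eps n^2)$. By Corollary \ref{limit}, there are at most $Z(E)\binom h{\eps h}e^{O(\eps^2)n^2}$ such pairs. For small $\eps$, Theorem \ref{transfer} applies.
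\end{proof}

A triangle \emph{splits} $\Gamma$ if it has one or two edges in $\Gamma$.

\begin{lemma}\label{connected}
For $\alpha>0$ there is $c>0$ such that whp every $\Gamma\subset E$ with $\alpha n^2\le|\Gamma|\le|E|-\alpha n^2$ is split by more than $cn^2$ triangles of the core of $T$.
\end{lemma}
\begin{proof}
Choose $\eps$ small in terms of $\alpha$, and $c$ small in terms of $\eps$. Suppose $\Gamma\subset E^-$ is split by $j$ triangles of $X^-$. Applying Lemma \ref{free} to the triangles inside $\Gamma$ shows that $|\Gamma|\le50j$ or $|\Gamma|\ge\delta'n^2$, for an absolute $\delta'>0$.

Call $\Gamma$ thin if $j\le cn^2$. Take a maximal family of thin sets pairwise differing in at least $\delta'n^2$ edges. It has at most $2^{1/\delta'}$ members. Otherwise take one more than this many. Each cell of their Venn diagram has size $O(cn^2)$ or at least $\delta'n^2$, and two of the sets agree on all the large cells, a contradiction. Every thin set is within $100cn^2$ edges of a member of the family.

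Suppose a typical completion contradicts the lemma. Then there is a member $\Gamma'$ such that $\Gamma'$ and $E^-\setminus\Gamma'$ both have at least $\alpha n^2/2$ edges, and only $O(\sqrt cn^2)$ new triangles have exactly one of their two $E^-$-sides in $\Gamma'$. However, a proportion $\Omega_\alpha(1)$ of the two-edge paths of $E^-$ have exactly one edge in $\Gamma'$. If not, almost every vertex would have alm~ost all or almost none of its edges in $\Gamma'$, and both kinds of vertex would be common. The edges between the two kinds rule this out. Since $F$ is quasirandom, a uniform completion has on average $\Omega_\alpha(s)$ such new triangles. Chernoff's bound and Lemma \ref{resample} finish the proof.
\end{proof}

We add this property to the definition of a typical core.

\begin{lemma}\label{support}
Fix a prime $p$ and $\alpha,\eta>0$, and let $\eps$ be sufficiently small. Whp over $F$, the space of $\F_p$-cocycles of $X^-$ on $E^-$ has dimension at most $s+o(n^2)$. Those vanishing on any given $\alpha n^2$ edges of $E^-$ form a space of dimension at most $\eta\eps n^2$.
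\end{lemma}
\begin{proof}
Perturb the incidence graph of $X$. Independently, delete each triangle with probability $\eps$, or with probability $\eps/2$ replace it by three nodes, each joined to one of its edges. Lemma \ref{bls} applies with left generating function $L(\eps+(1-\eps)z)$ and right generating function $(1-\frac32\eps)z^3+\frac32\eps z$. The function to be maximized becomes
\[\Phi_\eps(z)=L\big(1-(1-\tfrac32\eps)z^2-\tfrac\eps2\big)-(1-\tfrac32\eps)(1-3z^2+2z^3).\]
Its $\eps$-derivative at $\eps=0$ vanishes at $z=0$ and at $z=1$. By \eqref{Phi}, $\phi(\eps):=\max\Phi_\eps=o(\eps)$ as $\eps\to0$. So whp every $\Gamma\subset E$ has at least $|\Gamma|-(\phi(\eps)+o(1))n^2$ neighbours in the perturbed graph.

Fix $\alpha'\le\min(\alpha,\eta^2/100)$. If $N_i$ triangles have $i$ edges in $\Gamma$, its expected number of neighbours is $|X(\Gamma)|-\eps(N_1+N_2/2)$. Using one small value of $\eps$ and Lemma \ref{connected}, we find $c'>0$ with
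\[|X(\Gamma)|\ge|\Gamma|+c'n^2\qquad\text{whenever }\alpha'n^2\le|\Gamma|\le|E|-\alpha'n^2.\]
Now take $\eps<c'$ much smaller, and let $Y$ be $X$ after the deletions alone. These sets $\Gamma$ still have $|Y(\Gamma)|\ge|\Gamma|$. Given $Y$, choose $\Gamma$ of size at most $\alpha'n^2$ maximizing $|\Gamma|-|Y(\Gamma)|$. Whp the replacements give it at most $2\eps\sqrt{\alpha'}n^2$ further neighbours. So this maximum is at most $\eta\eps n^2/2$. By Lemma \ref{rank}, the cocycles of $Y$ on $E$ vanishing on any $\alpha n^2$ edges have dimension at most $\eta\eps n^2$.

A cocycle of $X^-$ extends to $E$ so as to violate at most one designated triangle at each hinge in $F$. Distinct hinges share no triangle, so we may couple these designated triangles to lie in $X\setminus Y$. This proves the second claim. For the first, Lemmas \ref{bls} and \ref{rank} show that the cocycles of $X$ on $E$ have dimension $o(n^2)$.
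\end{proof}

For a $\Q/\Z$-valued cochain $f$ and a graph $\Gamma$, let $A_\Gamma(f)$ be the Hermitian matrix with entries $e^{2\pi if(xy)}$ on $\Gamma$ and zero elsewhere.

\begin{lemma}\label{dichotomy}
Fix $b,m$ and $\eta_0>0$. Whp no cochain $f$ on $E$ with $bf=0$ that violates at most $m$ triangles of the core of $T$ has $\|A_E(f)\|/(\mu n)\in[\eta_0,1-\eta_0]$.
\end{lemma}
\begin{proof}
We verify the hypothesis of Lemma \ref{resample}, choosing small $\eta,\alpha,\eps$ in this order. Let $\mu^-$ be the density of $E^-$, and put $A_j=A_{E^-}(jf)/(\mu^-n)$ for $j\in\Z/b\Z$. Call a cochain $f$ on $E^-$ \emph{bad} if $bf=0$, it violates at most $m$ triangles of $X^-$, and $\|A_1\|\in[\eta_0/2,1-\eta_0/2]$. We must show that, for all but an exponentially small fraction of completions, no bad cochain extends with at most $m$ violations.

\emph{The chance of extending.}
The two new triangles on $xz\in F$ can both be satisfied only if the two paths from $x$ to $z$ have the same $f$-sum. For two independent random paths, the probability of this is
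\[\frac1b\sum_j\frac{|(A_{E^-}(jf)^2)_{xz}|^2}{\operatorname{codeg}_{E^-}(x,z)^2},\]
which is at least $1/b$. As $F$ and $E^-$ are quasirandom, its average over $F$ is $\alpha_4+o(1)$, uniformly in $f$, where $\alpha_4=b^{-1}\sum_j\tr A_j^4$. By the arithmetic--geometric mean inequality, $f$ extends with probability at most $n^{O(1)}(\alpha_4+o(1))^s$.

\emph{Profiles.}
The weak regularity lemma \cite{FK} gives a partition of $[n]$ into boundedly many nearly equal parts such that the indicator of each value of $f$ is close in cut norm to its averages over the cells. Let $\pi_{xy}$ be the law of $f$ on the directed edges of $E^-$ in the cell of $(x,y)$. There are $e^{O(n)}$ such \emph{profiles} $\pi$. Let $\bar A_j(x,y)=n^{-1}\sum_a\pi_{xy}(a)e^{2\pi ija}$. We may make $\|A_j-\bar A_j\|$ as small as we wish. By Parseval,
\[\alpha_2:=\E_{xy\in E^-}\,\pi_{xy}(f(xy))=b^{-1}\sum_j\tr\bar A_j^2+o(1),\]
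and $\alpha_2\ge1/b$ depends only on the profile. All eigenvalues of the $\bar A_j$ lie in $[-1,1]$. For bad $f$, one eigenvalue of $\bar A_1$ is bounded away from $0$ and $\pm1$. Hence $\alpha_4\le(1-c)\alpha_2$, with $c=c(b,\eta_0)>0$.

\emph{The number of bad cochains with a given profile.}
Choose $s'=\lceil(1+\eta)s\rceil$ independent uniform directed edges $e_i$ of $E^-$, and targets $a_i$ with laws $\pi_{e_i}$. Say $f$ passes if $f(e_i)=a_i$ for all $i$. Each $f$ with profile $\pi$ passes with probability $\alpha_2^{s'}$. Given that it passes, the $e_i$ are independent, with density at most $b$ relative to uniform.

For a prime $p\mid b$, impose vanishing at $e_1,e_2,\dots$ in turn on the $\F_p$-cocycles of $X^-$. By Lemma \ref{support}, each condition lowers the dimension with probability $1-O(b\alpha)$, as long as the dimension exceeds $\eta\eps n^2$. So with conditional probability at least $1/2$, the final dimension is at most $\eta\eps n^2$ for all $p\mid b$. On this event, which depends only on the $e_i$, at most $n^{O(1)}b^{\eta\eps n^2}$ bad cochains pass. Taking expectations, at most $n^{O(1)}b^{\eta\eps n^2}\alpha_2^{-s'}$ bad cochains have profile $\pi$.

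Since $s=\Theta(\eps n^2)$, the expected number of bad cochains that extend is at most
\[e^{O(n)}\,b^{O(\eta)s}\,(1-c+o(1))^s.\]
For small $\eta$ this is at most $e^{-cs/2}$.
\end{proof}

Call a cocycle $f$ a \emph{code} if $\|A_{K_n}(f)\|=o(n)$. This depends only on its class.

\begin{theorem}\label{classification}
Fix $b$ and $m$. Whp, whenever $T^-$ is $T$ with at most $m$ core triangles deleted, every character of $H_1(T^-)$ of order dividing $b$ is special or a code.
\end{theorem}
\begin{proof}
Represent the character by $f$ with $bf=0$. By Lemma \ref{dichotomy}, $\|A_E(f)\|$ is $o(n)$ or $(1-o(1))\mu n$.

In the second case, quasirandomness of $E$ forces the extremal eigenvector to have nearly constant modulus. Let $u_x$ be its phases. For one choice of sign, $e^{2\pi if(xy)}=\pm u_x\bar u_y+o(1)$ on almost all of $E$. Raising to the power $2b$ shows that almost all $u_x^{2b}$ are close to one number, which we may take to be $1$. After rounding the $u_x$ to $2b$-th roots of unity, equality holds on almost all of $E$. The minus sign would make $f$ violate almost all of $X$. So $f$ agrees with a coboundary on all but $o(n^2)$ edges of $E$, and is special by Theorem \ref{gap}.

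In the first case we must pass from $E$ to $K_n$. Give the edges of $E$ height $0$. Give a used edge $e$ height one more than the largest height of the other sides of $\sigma(e)$. Condition on $X$ and the heights. The apexes of the $\sigma(e)$ are then independent, each uniform on the set $Z_e$ of vertices giving the right height.

By Corollary \ref{core}, all but $\eta n^2$ edges have height at most a large constant $K$. For small $c>0$, whp at most $\eta n^2$ used edges of height at most $K$ have $|Z_e|<cn$. This follows from \eqref{crude} and a union bound over the $(K+2)^{n^2}$ truncated height functions.

Let $B_j$ be $A_{K_n}(f)$ restricted to edges of height at most $j$, with $B_{-1}=0$. Given the lower layers, an entry $xy$ of height $j+1$ has mean $(B_j^2-B_{j-1}^2)_{xy}/|Z_{xy}|$. If $\|B_j\|$ and $\|B_{j-1}\|$ are $o(n)$, these means form a matrix of Frobenius norm $O(\sqrt\eta n)+o(n)$. By Hoeffding's inequality and a net, the layer deviates from its mean by $\eta n$ in operator norm with probability at most $e^{-\Omega(\eta^2n^2)}$. There are only $e^{o(n^2)}$ possibilities for $f|_E$, by Lemmas \ref{rank} and \ref{bls}. As $\eta$ is arbitrary, induction gives $\|B_j\|=o(n)$ for each fixed $j$, simultaneously for all these $f$. Letting $K\to\infty$ shows that $f$ is a code.
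\end{proof}

\section{Comparison to uniform random matrices}\label{s:end}
Choose distinct $\sigma_1,\dots,\sigma_m$ uniformly from the core of $T$, orient them at random, and delete them to get $T^-$. Then $H_1(T^-)$ has rank $m$, and $H$ is its quotient by the classes $\partial\sigma_i$. Let $\tau,\tau_1,\dots,\tau_m$ be independent uniform oriented triangles on $[n]$.

\begin{lemma}\label{fourier}
Fix $m$ and $b$. Whp $\Sigma(T^-)=\Sigma$, and every character $\chi$ of $H_1(T^-)$ with $b\chi=0$ satisfies
\begin{equation}\label{expansion}
\E_\tau\,e^{2\pi i\chi(\partial\tau)}=\mathbf 1_{\chi\in\Sigma(T^-)}+o(1).
\end{equation}
The laws of $(T^-,\sigma_1,\dots,\sigma_m)$ and $(T^-,\tau_1,\dots,\tau_m)$ are at total variation distance $o(1)$.
\end{lemma}
\begin{proof}
Choose the $\sigma_i$ uniformly from $T$ instead, and condition on all of them lying in $X$. Since $|X|/N$ is concentrated and bounded below, this changes the joint law by $o(1)$. By Lemma \ref{special}, whp $\Sigma(T^-)=\Sigma$. Moreover, up to probability $o(1)$, the conditioning event is the event $2\Sigma(T^-)=0$, which depends only on $T^-$. So, up to an error $o(1)$, the $\sigma_i$ given $T^-$ are distributed as the $\tau_i$ conditioned to complete a hypertree.

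As $\rank\Sigma$ is tight, whp each special character has a representative supported on $n^{o(1)}$ edges. This gives \eqref{expansion} for special characters. For a code with matrix $A$, the left side is $\tr A^3/(6\binom n3)=o(1)$. So \eqref{expansion} follows from Theorem \ref{classification}.

Apply \eqref{expansion} with $b$ a large odd prime. The images of the $\partial\tau_i$ in $(H_1(T^-)/\mathrm{torsion})\otimes\F_b\simeq\F_b^m$ are asymptotically uniform. So the $\tau_i$ complete a hypertree with probability at least $1-2/b-o(1)$. Since $b$ is arbitrary, the conditioning on the $\tau_i$ is negligible.
\end{proof}

\begin{lemma}\label{torsionfree}
For each prime $p$, $\lim_{m\to\infty}\limsup_{n\to\infty}\Prob(H_1(T^-)\text{ has }p\text{-torsion})=0$.
\end{lemma}
\begin{proof}
If there is $p$-torsion, then $T^-$ has a nonzero $2$-cycle over $\F_p$. Its support has no free edge, so it lies in $X$ and has at least $\delta n^2$ triangles, by Lemma \ref{free}. A further random core triangle $\sigma_{m+1}$ lies in this support with probability at least $\delta$. In that case $\partial\sigma_{m+1}$ vanishes in $H_1(T^-\setminus\{\sigma_{m+1}\};\F_p)$, a space of dimension at least $m+1$. By Lemma \ref{fourier} for $m+1$ triangles, this has probability at most $\E\min(1,|\Sigma|p^{-m-1})+o(1)$. Now use the tightness of $|\Sigma|$.
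\end{proof}

\begin{proof}[Proof of Theorem \ref{enriched}]
Fix a large $m$, and put $\Z_P=\prod_{p\in P}\Z_p$. By Lemma \ref{torsionfree}, with probability close to $1$ we have $V:=H_1(T^-)\otimes\Z_P\simeq\Z_P^m$. Condition on such a $T^-$ with $\rank\Sigma_P=r$. The isomorphism type in question can be tested modulo a fixed integer $b$. By Lemma \ref{fourier} and Fourier inversion on $V/bV$, we may replace the $\partial\sigma_i$ by independent Haar-random elements of $\Sigma_P^\perp\le V$, with error $o(1)$.

Let $\Sur^*(V,G)$ be the set of surjections whose transposes carry $\Sigma_G$ onto $\Sigma_P$. The group $\Aut(V)$ is transitive on the elementary abelian $2$-subgroups of rank $r$ in $\widehat V$. So, as $m\to\infty$,
\[\#\Sur^*(V,G)\sim|G|^m\,2^{-rm}\,|\mathrm{GL}_r(\F_2)|.\]
These surjections have $\#\Sur^*(V,G)/|\Aut(G,\Sigma_G)|$ distinct kernels. Each kernel is free of rank $m$ and has index $|G|/2^r$ in $\Sigma_P^\perp$. Our $m$ random elements generate it with probability $(2^r/|G|)^m\prod_{p\in P}\prod_{i\le m}(1-p^{-i})$. Multiplying, and letting first $n$ and then $m$ tend to infinity, gives the formula.

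By Lemma \ref{special}, it remains to show $\liminf\Prob(\Sigma\ne0)>0$. Let $\xi$ be the probability that a given edge is free in $T$. We claim that $\xi$ is bounded below. If $\xi\to0$ along a subsequence, then whp $|T\setminus X|=o(n^2)$, by the tail bound in Corollary \ref{core} and Lemma \ref{degrees}. By Corollary \ref{limit}, with probability bounded below $\sigma_1$ then has an edge that is free in $T\setminus\{\sigma_1\}$. But Lemma \ref{fourier} bounds this probability by $3\xi+o(1)$, a contradiction.

By Lemma \ref{local}, the free edges of $T$ whp form $(\xi^5/10+o(1))n^5$ pentagons $v_0v_1v_2v_3v_4$. Given one, replace the five triangles on its edges by the M\"obius strip $\{v_iv_{i+1}v_{i+2}:i\in\Z/5\Z\}$, as in \cite{Mes2}. The strip has determinant $\pm2$ on these five edges, so the result is a hypertree. The cochain equal to $\frac12$ on the pentagon is a nonzero special class of it.

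Suppose the original hypertree had $\Sigma=0$. Then every pentagon of this kind in the new hypertree shares an edge with one of the ten changed triangles, and each edge lies in at most two such pentagons. So the switch can be undone in $O(n^5)$ ways. Hence $\Prob(\Sigma\ne0)\ge c\,\xi^5\,\Prob(\Sigma=0)-o(1)$ for an absolute $c>0$, which completes the proof.
\end{proof}

\end{document}
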